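\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\PP}{\mathbb{P}}

\title[Restricted projections and absolute continuity]{Restricted families of projections and absolute continuity: Tangencies of any finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28A78; 28A80; 42B10}
\keywords{Restricted projections, transversality, self-similar measures}

\begin{document}
\begin{abstract} Marstrand's projection theorem, including absolute continuity, is proved for every smooth one-parameter family of maps from a compact metric space to $\R$ in which tangencies have bounded order, and for the jets of such a family. Transversality is not needed. Consequently, in any non-degenerate analytic family of iterated function systems on the line, the projection of an ergodic measure is absolutely continuous for a.e.~parameter at which the entropy exceeds the Lyapunov exponent. The analogous result is proved for irreducible self-similar measures in $\R^d$, for every $d$. This upgrades Hochman's a.e.~dimension formula to absolute continuity.
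\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega$ be a compact metric space, let $J$ be a compact interval, and let $F: J \times \Omega \to \R$ be such that $\partial_t^i F$ is continuous for every $i \geq 0$. Say that $F$ has \emph{finite type} if there is an integer $k$ such that
\begin{equation} \label{finitetype} \max_{0 \leq i \leq k} \left\lvert \partial_t^i F(t,\omega) - \partial_t^i F(t, \omega') \right\rvert \gtrsim \dist(\omega, \omega'), \qquad t \in J, \quad \omega, \omega' \in \Omega. \end{equation}
Given $m \geq 1$, define $\pi_t : \Omega \to \R^m$ by
\[ \pi_t(\omega) = \left( F(t,\omega), \partial_t F(t,\omega), \dotsc, \partial_t^{m-1} F(t,\omega) \right). \]
Write $\dim$ for Hausdorff dimension and $\mathcal{L}^m$ for Lebesgue measure.

\begin{theorem} \label{mainthm} Let $F$ have finite type, and let $A \subseteq \Omega$ be an analytic set. Then $\dim \pi_t(A) \geq \min\{m, \dim A\}$ for a.e.~$t \in J$, and if $\dim A > m$ then $\mathcal{L}^m(\pi_t(A))>0$ for a.e.~$t \in J$.

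More precisely, if $\alpha>m$ and $\mu$ is a Borel measure on $\Omega$ with $\mu(B(\omega,r)) \lesssim r^{\alpha}$, then there is a $p>1$ such that $\pi_{t\#}\mu \in L^p(\R^m)$ for all $t$ outside a set of dimension strictly less than $1$. \end{theorem}

For a smooth curve $\gamma$ in $S^2$ with $\det(\gamma,\gamma',\gamma'') \neq 0$, the function $F(t,x) = \langle x, (\gamma \times \gamma')(t) \rangle$ on a ball in $\R^3$ has finite type with $k=2$. When $m=2$, the map $\pi_t$ is the projection onto the plane $\gamma(t)^{\perp}$, written in suitable coordinates. Fässler and Orponen \cite{FO} conjectured that these projections obey Marstrand's dimension formula. Harris \cite{harris21} proved this for $\dim A \leq 3/2$, and Gan, Guo, Guth, Harris, Maldague and Wang \cite{GGGHMW} proved it in full. For projections onto lines see \cite{PYZ,harrislength}. When $\Omega \subseteq \R^n$ and $F$ is linear in $\omega$, the dimension bound in Theorem~\ref{mainthm} is due to Gan, Guo and Wang \cite{GGW}, and positive measure is due to Jeon and Oh \cite{JO}. Nonlinear dimension bounds with $m=1$ are due to Zahl \cite{zahl}.

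The main point of Theorem~\ref{mainthm} is absolute continuity for an arbitrary metric space $\Omega$. This is the setting of Peres and Schlag \cite{PS}, whose transversality condition corresponds to $k=m=1$. Transversality is hard to verify and often false, whereas finite type usually follows from compactness alone. The standard example is the following. Let $\Sigma = \{1, \dotsc, \ell\}^{\mathbb{N}}$, with shift $\sigma$. Given contractions $\varphi_{1,t}, \dotsc, \varphi_{\ell,t}$ depending smoothly on $t \in J$, let
\[ \Pi_t(\omega) = \lim_{n \to \infty} \varphi_{\omega_1,t} \circ \dotsb \circ \varphi_{\omega_n,t}(0). \]
Call the family \emph{non-degenerate} if $t \mapsto \Pi_t(\omega) - \Pi_t(\omega')$ has no zero of infinite order whenever $\omega \neq \omega'$. For real-analytic families this only asks that none of these functions vanish identically, which is the condition used by Hochman \cite{hochman1}.

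\begin{theorem} \label{linethm} Let $\varphi_{i,t} : [0,1] \to [0,1]$ be a non-degenerate family which is $C^{\infty}$ in $(t,x)$, with $0< \lvert \varphi_{i,t}' \rvert < 1$. Let $\mu$ be an ergodic $\sigma$-invariant probability measure of entropy $h$, and let
\[ \chi(t) = -\int \log \left\lvert \varphi_{\omega_1,t}'(\Pi_t(\sigma \omega)) \right\rvert \, d\mu(\omega). \]
Then $\Pi_{t\#}\mu$ is absolutely continuous for a.e.~$t$ such that $h > \chi(t)$. \end{theorem}

For similarities, the method works in every dimension.

\begin{theorem} \label{ssthm} Let $\varphi_{i,t}(x) = r_i(t) O_i(t) x + a_i(t)$ be a non-degenerate real-analytic family of similarities of $\R^d$, with $0<r_i(t)<1$ and $O_i(t) \in O(d)$. Assume that for each $t$ the matrices $O_i(t)$ have no common invariant subspace except $\{0\}$ and $\R^d$. Let $(p_i(t))_i$ be a positive probability vector which is Hölder continuous in $t$, and let $\nu_t = \sum_i p_i(t) \varphi_{i,t\#} \nu_t$ be the self-similar measure. Then for a.e.~$t$ such that
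\[ s(t) := \frac{\sum_i p_i(t) \log p_i(t)}{\sum_i p_i(t) \log r_i(t)} > d, \]
the measure $\nu_t$ is absolutely continuous, with density in $L^p$ for some $p>1$. \end{theorem}

The first result of this kind was Solomyak's theorem on Bernoulli convolutions \cite{solomyak}. Under transversality, Theorem~\ref{linethm} is due to Simon, Solomyak and Urba\'nski \cite{SSU}. Under the hypotheses of Theorem~\ref{ssthm}, Hochman \cite[Theorem~1.11]{hochmand} proved that
\begin{equation} \label{hochman} \dim \nu_t = \min\{d, s(t)\} \end{equation}
outside a set of parameters of dimension zero, which does not depend on the probability vectors. Shmerkin \cite{shmerkin14} obtained absolute continuity by writing a measure as a convolution of one factor of full dimension and another with power Fourier decay. That approach has been applied to homogeneous systems \cite{SS}, and to particular inhomogeneous families on the line and in the plane \cite{SSS,KO,SSp}. There are also criteria for individual measures, which need $s$ to be large \cite{LV,KK}. To my knowledge, Theorem~\ref{ssthm} is new even for $d=1$.

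The proofs share with \cite{shmerkin14} the principle that full dimension, together with any power gain, gives absolute continuity. Here the gain comes from the parameter. Regard $t$ as time, so that a projected measure is a superposition of small moving pieces. Full dimension makes each piece nearly flat. If the dimension before projecting is larger than that of the target, then many pieces overlap, and finite type forces their velocities to differ. Their high frequency parts are then almost orthogonal in space and time.

Section~\ref{polysection} proves a discretised dimension estimate for polynomials. Section~\ref{avsection}, which does not depend on it, contains the orthogonality argument. Theorems~\ref{mainthm} and \ref{linethm} are proved in Section~\ref{mainsection}, and Theorem~\ref{ssthm} in Section~\ref{sssection}. Section~\ref{discussion} describes what is left open.

\section{Discretised projection theorem for polynomials} \label{polysection}

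Let $\mathcal{P}_K = [-1,1]^{K+1}$ be the set of polynomials of degree at most $K$ with coefficients in $[-1,1]$. Write $j^m_t f = (f(t), \dotsc, f^{(m-1)}(t))$, or $j_t f$ if $m$ is understood.

\begin{proposition} \label{discretised} Let $K, m \geq 1$, $0 < \alpha \leq m$ and $\eta>0$. There exists $c>0$ such that the following holds for all small $\delta>0$ and all $M \geq 1$. Let $\mu$ be a measure on $\mathcal{P}_K$ of mass at most $1$, with $\mu(B) \leq M r^{\alpha}$ for every cube $B$ of side $r \geq \delta$. Then the set of $(f,t) \in \mathcal{P}_K \times [-1,1]$ with
\begin{equation} \label{heavy} \mu\{ g : \lvert j_t g - j_t f \rvert \leq \delta \} \geq M \delta^{\alpha - \eta} \end{equation}
has $\mu \times \mathcal{L}^1$ measure at most $\delta^c$. \end{proposition}

This is a form of the theorem of Gan, Guo and Wang \cite{GGW} for the moment curve, and the statement is not claimed to be new. The proof below is elementary and does not use decoupling. To avoid repeated pigeonholing, it is written in terms of Hrushovski's coarse dimension; see \cite{hrushovski} and \cite[Section~2.1]{BB}.

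Work in a nonprincipal ultrapower of $(\R,+,\cdot,<,\mathbb{Z})$, and let $\delta>0$ be infinitesimal. Finite sets of rational tuples are coded by integers, so their cardinalities are definable. For a rational tuple $a$ and a countable set of parameters $C$, let
\[ \dd(a \mid C) = \inf\left\{ \operatorname{st} \frac{\log \# S}{\log(1/\delta)} : a \in S, \ S \text{ definable over } C \right\}, \]
where $\operatorname{st}$ is the standard part. Fixed parameters, such as $\delta$, are omitted from the notation. The number $\dd(a \mid C)$ depends only on the type of $a$ over $C$, it does not increase when $C$ is enlarged, and
\[ \dd(a,b \mid C) = \dd(a \mid b, C) + \dd(b \mid C). \]
Given $a$, $C$ and $C'$, there is an $a'$ with the same type as $a$ over $C$ such that $\dd(a' \mid C, C') = \dd(a \mid C)$. When $C'$ contains everything chosen so far, $a'$ will be called an \emph{independent copy} of $a$ over $C$. Say that $a$ is \emph{determined} by $C$ if $\dd(a \mid C)=0$.

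For real $s$, the number $\delta^s$ is rounded to a power of $2$, and $[a]_s$ denotes $a$ rounded to the grid of spacing $\delta^s$. If $a \in \R^n$ and $\lvert a \rvert \leq \delta^{-o(1)}$, then $\dd([a]_s \mid C)$ vanishes at $s=0$, and is nondecreasing and $n$-Lipschitz in $s$.

In the next two lemmas, $f \in \mathcal{P}_K$ and $t \in [-1,1]$ lie on the $\delta$-grid, and $\dd(t \mid f) = 1$. The first lemma is an entropy decrement argument, in the sense of \cite{tao}.

\begin{lemma} \label{decrement} If $\lvert \lambda \rvert \leq \delta^{-o(1)}$, then for a.e.~$\tau \in (0,1)$,
\[ \dd\left( [t]_{\tau+\epsilon} \mid f, [t]_{\tau}, [\lambda]_{\epsilon} \right) = \epsilon - o(\epsilon) \quad \text{as } \epsilon \to 0. \] \end{lemma}
\begin{proof} Let $G(\tau, \epsilon) = \dd([\lambda]_{\epsilon} \mid f, [t]_{\tau}) \in [0,\epsilon]$. By additivity, the left-hand side equals $\epsilon - e(\tau,\epsilon)$, where $e(\tau,\epsilon) = G(\tau,\epsilon) - G(\tau+\epsilon,\epsilon)$ is nonnegative and nondecreasing in $\epsilon$. By telescoping, $\int_0^{1-\epsilon} e(\tau,\epsilon) \, d\tau \leq \epsilon^2$. Hence the sum of $e(\tau,\epsilon)/\epsilon$ over small dyadic $\epsilon$ is finite for a.e.~$\tau$, and the lemma follows. \end{proof}

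\begin{lemma} \label{jets} There exists $u \in [0,1]$ with $\dd([j_t f]_1 \mid t) \geq \dd([f]_u) + m(1-u)$. \end{lemma}
\begin{proof} Let $u \in [0,1]$ be maximal such that $[f]_u$ is determined by $(t, [j_tf]_1)$. Since $\dd(t \mid f) = \dd(t)$,
\[ \dd([j_tf]_1 \mid t) = \dd([f]_u) + \dd([j_tf]_1 \mid t, [f]_u). \]
Assume that $u<1$, and add $[f]_u$ to the fixed parameters.

Let $\widetilde{f}$ be an independent copy of $f$ over $(t, [j_tf]_1)$. Let $g = \widetilde{f}-f$, and define $a_i \in [u,\infty]$ by $\lvert g^{(i)}(t) \rvert = \delta^{a_i+o(1)}$. Then $a_i \geq 1$ for $i<m$. Moreover $\min_i a_i = u$. Otherwise $[\widetilde{f}]_v$ would be determined by $f$ for some $v>u$, and hence by $(t,[j_tf]_1)$, contrary to the choice of $u$. For $0 \leq i < m$ and $\tau \in [0,1]$, let
\[ s_i(\tau) = \min\left\{ 1, \min_{q \geq m} \left( a_q + (q-i) \tau \right) \right\}, \qquad Z_{\tau}(f,t) = \left( [f^{(i)}(t)]_{s_i(\tau)} \right)_{0 \leq i<m}. \]
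Each $s_i$ increases from $u$ to $1$, and $h(\tau) := \dd(Z_{\tau}(f,t) \mid t)$ is Lipschitz. It therefore suffices to show that $h' \geq \sum_i s_i'$ a.e.

Fix a $\tau$ at which $h$ and all the $s_i$ are differentiable, and at which $a_q+q\tau$ is minimised by a unique $q \geq m$. Let $\lambda = \delta^{-a_q} g^{(q)}(t)$. It may be assumed that Lemma~\ref{decrement} holds at $\tau$ for both $(f,t,\lambda)$ and $(\widetilde{f},t,\lambda)$. Call $i$ active if $s_i(\tau)<1$, and let $n$ be the number of active indices. There is nothing to prove if $n=0$. By Taylor expansion, if $\lvert T-t \rvert \lesssim \delta^{\tau}$ then $\lvert g^{(i)}(T) \rvert \leq \delta^{s_i(\tau)-o(1)}$ for all $i<m$. For active $i$ and small $\epsilon>0$, more precisely,
\begin{equation} \label{dominant} \delta^{-s_i(\tau)} g^{(i)}(T) = \frac{\lambda}{(q-i)!} \left( \frac{T-t}{\delta^{\tau}} \right)^{q-i} + O(\delta^{\epsilon}), \end{equation}
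up to a fixed bounded factor caused by rounding the powers of $\delta$.

Form a chain of polynomials as follows. Let $(f_0,f_1,t_1) = (f,\widetilde{f},t)$. For $1 \leq l<n$, let $(f_{l+1},t_{l+1})$ be an independent copy of $(f_{l-1},t_l)$ over $(f_l, [t]_{\tau}, [\lambda]_{\epsilon})$. Finally, let $t_*$ be an independent copy of $t_n$ over $(f_n, [t]_{\tau})$. Then $(f_n,t_*)$ has the same type as $(f,t)$. Let
\[ C = (f, t_*, [t]_{\tau}, [\lambda]_{\epsilon}), \qquad \zeta = \left( \delta^{-\tau}(t_*-t_l) \right)_{1 \leq l \leq n}. \]
By Lemma~\ref{decrement}, each $[t_l]_{\tau+\epsilon}$ has dimension $\epsilon - o(\epsilon)$ over $f$, $[t]_{\tau}$, $[\lambda]_{\epsilon}$ and the earlier times. The time $t_*$ has the largest possible dimension $1-\tau$ over all of these. Hence
\begin{equation} \label{zeta} \dd([\zeta]_{\epsilon} \mid C) = n \epsilon - o(\epsilon). \end{equation}
Each $(-1)^{l-1}(f_l-f_{l-1})$ obeys the same estimates as $g$, with $t_l$ in place of $t$. Thus $Z_{\tau}(f_n,t_*)$ is determined by $C$. For active $i$, summing \eqref{dominant} gives
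\[ \delta^{-s_i(\tau)} (f_n-f)^{(i)}(t_*) = \frac{\lambda P_i(\zeta)}{(q-i)!} + O(\delta^{\epsilon}), \qquad P_i(\zeta) := \sum_{l=1}^n (-1)^{l-1} \zeta_l^{q-i}. \]

The exponents $q-i$ are distinct and positive. The Jacobian of $P=(P_i): \R^n \to \R^n$ is therefore a nonzero multiple of a generalised Vandermonde determinant, and does not vanish identically. By \eqref{zeta} and the sublevel set estimate for polynomials, its modulus at $\zeta$ is at least $\delta^{o(\epsilon)}$. By Bézout's theorem and the area formula, the points where this lower bound holds, and where $P$ lies in a given $\delta^{\epsilon}$-cube, are covered by $\delta^{-o(\epsilon)}$ cubes of side $\delta^{\epsilon}$. Hence $\dd([P(\zeta)]_{\epsilon} \mid C) = n\epsilon - o(\epsilon)$.

Together with $C$, the tuple $Z_{\tau+\epsilon/q}(f_n,t_*)$ determines $[P_i(\zeta)]_{(q-i)\epsilon/q}$ for each active $i$. The remaining digits of $[P_i(\zeta)]_{\epsilon}$ have dimension at most $i\epsilon/q$. It follows that
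\[ h(\tau+\epsilon/q) - h(\tau) \geq \dd\left( Z_{\tau+\epsilon/q}(f_n,t_*) \mid C \right) \geq \sum_{i \text{ active}} (q-i) \frac{\epsilon}{q} - o(\epsilon). \]
This gives $h'(\tau) \geq \sum_i s_i'(\tau)$, as required. \end{proof}

\begin{proof}[Proof of Proposition~\ref{discretised}] Suppose there are counterexamples with $\delta \to 0$ and $c \to 0$. Necessarily $M \leq \delta^{-\alpha}$. Round $f$ and $t$ to the $\delta$-grid. For each $t$ on the grid, the jets $j_tf$ coming from pairs which satisfy \eqref{heavy} lie in $O(M^{-1} \delta^{\eta-\alpha})$ cubes of side $\delta$.

Pass to the ultrapower, with the discretised measure and exceptional set as fixed parameters, and write $M = \delta^{-a+o(1)}$. The exceptional set has measure $\delta^{o(1)}$. By countable saturation, it contains a pair $(f,t)$ which lies in no definable set of measure at most $\delta^{\kappa}$, for any real $\kappa>0$. Then $\dd(t \mid f)=1$, and $\dd([f]_u) \geq \alpha u - a$ for all $u \in [0,1]$. Lemma~\ref{jets} gives
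\[ \alpha - \eta - a \geq \dd([j_tf]_1 \mid t) \geq \alpha u - a + m(1-u) \geq \alpha - a, \]
which is a contradiction. \end{proof}

The ultrapower will not be used again.

\section{Averaging lemma} \label{avsection}

In this section, measures are defined on a class of functions $f: J \to \R^d$ with $\lVert f \rVert_{C^{m+1}} \lesssim 1$. Thus $j_tf \in \R^n$, where $n = dm$. Fix a Schwartz function $\psi$ on $\R^n$ such that $\widehat{\psi}$ is supported in $\{1/2 \leq \lvert \xi \rvert \leq 2\}$ and $\sum_{l \in \mathbb{Z}} \widehat{\psi}(2^l \xi) = 1$ for $\xi \neq 0$. Let $\psi_{\delta}(y) = \delta^{-n} \psi(y/\delta)$.

\begin{definition} \label{dispersed} A measure $\mu$ is \emph{$(\delta,\rho,\gamma,M)$-dispersed at $t$} if it is a finite sum of measures $\mu_B$, and there are positive weights $p_B \geq \lVert \mu_B \rVert$ with $\sum_B p_B \leq 1$, and points $(y_B,b_B) \in \R^n \times \R^d$, such that:
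\begin{enumerate}
\item[(i)] $\lvert j_tf - y_B \rvert + \lvert f^{(m)}(t) - b_B \rvert \lesssim \rho$ for $\mu_B$-a.e.~$f$;
\item[(ii)] $\mu_B\{ f : \lvert j_tf - y \rvert \leq \delta \} \lesssim M p_B (\delta/\rho)^n$ for all $y \in \R^n$;
\item[(iii)] $\sum_Q h_Q \lesssim \rho^{\gamma}$. Here $Q$ ranges over the grid cubes of side $\rho$ in $\R^n$, and $h_Q$ is the supremum over affine hyperplanes $H \subseteq \R^d$ of
\[ \sum \left\{ p_B : y_B \in Q, \ \dist(b_B,H) \leq \rho \right\}. \]
\end{enumerate} \end{definition}

The next lemma is a discretised relative of the velocity averaging lemmas of kinetic theory \cite{GLPS}.

\begin{lemma} \label{averaging} Let $0<\gamma \leq 1$, $M \geq 1$ and $\delta \leq \rho^{3m}$, with $\rho$ small. Let $\{\nu_t\}_{t \in J}$ be a measurable family of measures on $\R^n$, and let $E \subseteq J$. Suppose that for each $t_0 \in E$ there is a measure $\mu$ which is $(\delta,\rho,\gamma,M)$-dispersed at $t_0$, and which satisfies
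\[ \lVert (\nu_t - j_{t\#}\mu) \ast \psi_{\delta} \rVert_1 \leq \varepsilon \quad \text{whenever } \lvert t-t_0 \rvert \leq \rho. \]
Then
\[ \int_{\overline{E}} \lVert \nu_t \ast \psi_{\delta} \rVert_1 \, dt \lesssim \log(1/\delta) \left( \varepsilon + M^{1/2} \rho^{\gamma/(8m)} \right). \] \end{lemma}

\begin{proof} Let $R = \rho^{-1+\gamma/4}$ and $r = \rho^{1-\gamma/2}$. Write $\xi = (\xi_0, \dotsc, \xi_{m-1})$ with $\xi_i \in \R^d$, and let $D_{\tau}\xi = (R^{-1}\tau^{m-i} \xi_i)_i$. Let $\phi$ be a smooth function which equals $1$ on $B(0,1)$ and is supported in $B(0,2)$. For dyadic $\tau$, define $k_{\tau}$ by
\[ \widehat{k_{\tau}}(\xi) = \widehat{\psi}(\delta \xi) \left( \phi(D_{\tau}\xi) - \phi(D_{2\tau} \xi) \right). \]
Then $\psi_{\delta} = \sum_{\tau} k_{\tau}$. The nonzero terms have $R\delta \lesssim \tau \lesssim (R\delta)^{1/m} \leq \rho^2$, so there are $O(\log(1/\delta))$ of them. Each $k_{\tau}$ is the convolution of $\psi_{\delta}$ with a function of $L^1$ norm $O(1)$, and
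\begin{equation} \label{kernel} \lVert \nabla_{y_i} k_{\tau} \rVert_1 \lesssim R \tau^{i-m}, \qquad \int_{\lvert y \rvert \geq \rho} \lvert k_{\tau} \rvert \lesssim \rho. \end{equation}
For fixed $\tau$, cover $\overline{E}$ by intervals $[t_0-\tau,t_0+\tau]$ with $t_0 \in E$, of total length $O(1)$. It suffices to show that the average of $\lVert j_{t\#}\mu \ast k_{\tau} \rVert_1$ over such an interval is $O(M^{1/2} \rho^{\gamma/(8m)})$, where $\mu$ is dispersed at $t_0$.

Define linear maps $U_s$ and $V_s$ by
\[ (U_s y)_i = \sum_{l=i}^{m-1} \frac{s^{l-i}}{(l-i)!} y_l, \qquad (V_s b)_i = \frac{s^{m-i}}{(m-i)!} b. \]
Then $\det U_s = 1$ and $U_{-s}V_s = -V_{-s}$. By (i) and Taylor's theorem, if $\lvert s \rvert \leq \tau$ then for $\mu_B$-a.e.~$f$ the $i$th component of $j_{t_0+s}f - U_s j_{t_0}f - V_s b_B$ is $O(\tau^{m-i} \rho)$. Let $\lambda_B = j_{t_0\#} \mu_B$. By \eqref{kernel}, at a cost of $O(R\rho) = O(\rho^{\gamma/4})$, the measure $j_{(t_0+s)\#}\mu$ may be replaced by $\sum_Q \lambda_{Q,s}$, where
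\[ \lambda_{Q,s} = \sum_{B: \, y_B \in Q} (y \mapsto U_s y + V_s b_B)_{\#} \lambda_B. \]

Fix $Q$, restrict all sums to those $B$ with $y_B \in Q$, and let $p_Q = \sum_B p_B$. The measure $\lambda_{Q,s}$ is supported in a ball of radius $O(\rho)$. By Cauchy--Schwarz and \eqref{kernel},
\begin{equation} \label{L1L2} \lVert \lambda_{Q,s} \ast k_{\tau} \rVert_1 \lesssim \rho^{n/2} \lVert \lambda_{Q,s} \ast k_{\tau} \rVert_2 + \rho p_Q. \end{equation}
Apply Plancherel's theorem and substitute $\zeta = U_s^* \xi$. Since $D_{\tau} U_s^* D_{\tau}^{-1}$ and its inverse are bounded,
\[ \lVert \lambda_{Q,s} \ast k_{\tau} \rVert_2^2 \lesssim \int_{W} \Big\lvert \sum_B \widehat{\lambda_B}(\zeta) e^{2\pi i \langle \zeta, V_{-s} b_B \rangle} \Big\rvert^2 \, d\zeta, \]
where $W = \{ \lvert \zeta \rvert \lesssim \delta^{-1}, \ \lvert D_{\tau} \zeta \rvert \sim 1 \}$ does not depend on $s$. Given $\zeta \in W$, choose $l$ with $\tau^{m-l} \lvert \zeta_l \rvert \sim R$, and let $e = \zeta_l/\lvert \zeta_l \rvert$. Van der Corput's lemma for polynomial phases gives
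\[ \left\lvert \frac{1}{\tau} \int_{-\tau}^{\tau} e^{2\pi i \langle \zeta, V_{-s}(b_B-b_{B'}) \rangle} \, ds \right\rvert \lesssim K_{B,B'} := \left( 1 + R \lvert \langle e, b_B-b_{B'} \rangle \rvert \right)^{-1/m}. \]
Splitting according to whether $\lvert \langle e, b_B-b_{B'} \rangle \rvert \leq r$ shows that, uniformly in $\zeta$ and $B$,
\[ \sum_{B'} p_{B'} K_{B,B'} \lesssim \rho^{-\gamma/2} h_Q + \rho^{\gamma/(4m)} p_Q =: \kappa_Q. \]
By (ii), $\int_W \lvert \widehat{\lambda_B} \rvert^2 \lesssim M p_B^2 \rho^{-n}$. Schur's test with weights $p_B$ therefore yields
\[ \frac{1}{\tau} \int_{-\tau}^{\tau} \lVert \lambda_{Q,s} \ast k_{\tau} \rVert_2^2 \, ds \lesssim \kappa_Q \sum_B \frac{1}{p_B} \int_W \lvert \widehat{\lambda_B} \rvert^2 \lesssim M \rho^{-n} \kappa_Q p_Q. \]
Substitute this into \eqref{L1L2} and sum over $Q$. By Cauchy--Schwarz and (iii),
\[ \sum_Q (M \kappa_Q p_Q)^{1/2} \lesssim M^{1/2} \left( \rho^{\gamma/2} + \rho^{\gamma/(4m)} \right)^{1/2} \lesssim M^{1/2} \rho^{\gamma/(8m)}. \qedhere \]
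\end{proof}

\section{Proof of the main theorem} \label{mainsection}

In this section $d=1$, all scales are dyadic, and $c>0$ may decrease from line to line. The first lemma treats polynomials, and is a quantitative counterpart of \cite{JO} for the moment curve. The second reduces the general case to it.

\begin{lemma} \label{polydecay} Let $K \geq 1$ and $\alpha>m$. There exists $c>0$ such that, if $\mu$ is a probability measure on $\mathcal{P}_K$ with $\mu(B) \lesssim r^{\alpha}$ for all cubes $B$ of side $r \geq \delta$, then
\[ \int_{-1}^1 \lVert j_{t\#} \mu \ast \psi_{\delta} \rVert_1 \, dt \lesssim \delta^c. \] \end{lemma}

\begin{proof} It may be assumed that $\alpha \leq m+1$. Let $\gamma = (\alpha-m)/2$, and let $\epsilon>0$ be small. Decompose $\mu$ greedily. If $\mu'$ is the part which remains, choose a dyadic cube $B$ of side $\rho \in [\delta,\delta^{\epsilon}]$ which maximises $\mu'(B)/\rho^m$, and remove $\mu_B = \mu'|_B$. Stop when $\lVert \mu' \rVert < \delta^{\epsilon}$. Before this happens,
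\[ \delta^{(K+2)\epsilon} \lesssim \mu'(B) / \rho^m \lesssim \rho^{\alpha-m}, \]
so $\delta \leq \rho^{3m}$ if $\epsilon$ is small enough. There are $O(\log(1/\delta))$ values of $\rho$. It therefore suffices to treat the sum of the $\mu_B$ with one fixed $\rho$.

Let $p_B = \lVert \mu_B \rVert$. Given $t$, let $(y_B,b_B) = j^{m+1}_t f_B$, where $f_B$ is the centre of $B$. Then (i) of Definition~\ref{dispersed} holds.

By maximality, $\mu_B(B') \lesssim p_B (r/\rho)^m$ for all cubes $B'$ of side $r \geq \delta$. Rescale $B$ to unit size, and apply Proposition~\ref{discretised} to $\mu_B/p_B$ at scale $2\delta/\rho$, with exponent $m$ and $\eta = \epsilon\gamma/(8m)$. For each $t$, delete from $\mu_B$ those $f$ for which $(f,t)$ is exceptional. Then (ii) holds with $M = \delta^{-\eta}$.

Next apply Proposition~\ref{discretised} to $\mu$ and the jets $j_t^{m+1}$ at scale $C\rho$, where $C$ is a large constant. Outside a set of pairs $(f,t)$ of measure $O(\rho^c)$,
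\begin{equation} \label{velocity} \mu\left\{ g : \lvert j_t^{m+1} g - j_t^{m+1} f \rvert \leq C\rho \right\} \lesssim \rho^{m+\gamma}. \end{equation}
For each $t$, discard every $B$ which contains no $f$ satisfying \eqref{velocity}. Hyperplanes in $\R$ are points, so the remaining pieces have $h_Q \lesssim \rho^{m+\gamma}$. Only $O(\rho^{-m})$ cubes $Q$ occur, which gives (iii).

The deleted mass has integral $O(\delta^c)$ in $t$. By Chebyshev's inequality, it is at most $\delta^{c/2}$ outside a set of $t$ of measure $O(\delta^{c/2})$. Use the trivial bound on that set, and Lemma~\ref{averaging} on its complement. Since $M^{1/2} \rho^{\gamma/(8m)} \leq \delta^{\eta/2}$, the lemma follows. \end{proof}

\begin{lemma} \label{generaldecay} Let $F$ have finite type, and let $\mu$ be a probability measure on $\Omega$ with $\mu(B(\omega,r)) \lesssim r^{\alpha}$. If $0<\alpha \leq m$, then for a.e.~$t$ the measure $\pi_{t\#}\mu$ has lower local dimension at least $\alpha$ almost everywhere. If $\alpha>m$, then for some $c>0$,
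\begin{equation} \label{decay} \int_J \lVert \pi_{t\#} \mu \ast \psi_{\delta} \rVert_1 \, dt \lesssim \delta^c. \end{equation} \end{lemma}

\begin{proof} Assume that $\lvert F \rvert \leq 1$. Let $0<\theta<1/(2m)$, and choose $K \geq k$ with $\theta(K-m) \geq 2$. Cover $J$ by $O(\delta^{-\theta})$ subintervals $[t_0-\delta^{\theta}, t_0+\delta^{\theta}]$. On one of them write $t = t_0 + \delta^{\theta}T$, and let $f_{\omega}(T)$ be the Taylor polynomial of $F(t,\omega)$ of degree $K$ at $T=0$. For small $\delta$ it lies in $\mathcal{P}_K$, and
\begin{equation} \label{taylor} \pi_t(\omega) = \Lambda j_T f_{\omega} + O(\delta^2), \qquad \Lambda = \operatorname{diag}\left(1, \delta^{-\theta}, \dotsc, \delta^{-(m-1)\theta}\right). \end{equation}
By \eqref{finitetype}, $\lVert f_{\omega} - f_{\omega'} \rVert \gtrsim \delta^{k\theta} \dist(\omega,\omega')$. Hence the pushforward $\lambda$ of $\mu$ under $\omega \mapsto f_{\omega}$ satisfies
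\begin{equation} \label{frostman} \lambda(B) \lesssim \delta^{-k\theta\alpha} r^{\alpha} \quad \text{for all cubes $B$ of side $r$.} \end{equation}

Suppose first that $\alpha \leq m$. By \eqref{taylor}, \eqref{frostman} and Proposition~\ref{discretised},
\[ \pi_{t\#}\mu\left( B(\pi_t(\omega), \delta) \right) \lesssim \delta^{\alpha - k\theta\alpha - \theta} \]
outside a set of $(\omega,t)$ of measure $O(\delta^c)$. The first claim follows from the Borel--Cantelli lemma, on letting $\theta \to 0$.

Now suppose that $\alpha>m$. Fix $\alpha' \in (m,\alpha)$, and take $\theta$ so small that $(1+k\alpha)\theta < (\alpha-\alpha')/2$. The error in \eqref{taylor} contributes $O(\delta)$ to the $L^1$ norm. The multiplier $\widehat{\psi}(\delta \Lambda^{-1} \xi)$ has a kernel of $L^1$ norm $O(1)$, and is supported where $(2\delta)^{-1} \leq \lvert \xi \rvert \leq 2\delta^{-1-m\theta}$. Hence
\[ \lVert \pi_{t\#}\mu \ast \psi_{\delta} \rVert_1 \lesssim \delta + \sum_{\delta^2 \leq \delta' \leq 4\delta} \lVert j_{T\#} \lambda \ast \psi_{\delta'} \rVert_1. \]
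Fix $\delta'$, and decompose $\lambda$ greedily. If $\lambda'$ remains, remove its restriction to a dyadic cube $B$ of side $r \in [\delta',1]$ which maximises $\lambda'(B)/r^{\alpha'}$. Stop when $\lVert \lambda' \rVert < \delta^{\theta}$. By \eqref{frostman}, each chosen cube has $\delta^{\theta} \lesssim \delta^{-k\theta\alpha} r^{\alpha-\alpha'}$, and so $r \geq \delta^{1/2}$. After rescaling and normalising, each piece satisfies the hypothesis of Lemma~\ref{polydecay} with exponent $\alpha'$, at scale $\delta'/r \leq 4\delta^{1/2}$. Summing over the pieces, the scales $\delta'$ and the subintervals gives \eqref{decay}. \end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}] Let $\alpha>m$ and $g_{\delta}(t) = \lVert \pi_{t\#}\mu \ast \psi_{\delta} \rVert_1$. This function has Lipschitz constant $O(\delta^{-1})$. By \eqref{decay}, the set $\{g_{\delta} \geq \delta^{c/2}\}$ is therefore covered by $O(\delta^{-1-c/2})$ intervals of length $\delta^{1+c}$. The parameters which lie in infinitely many of these sets form a set of dimension at most $(1+c/2)/(1+c)$.

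For any other $t$, interpolation with $\lVert \pi_{t\#}\mu \ast \psi_{\delta} \rVert_{\infty} \lesssim \delta^{-m}$ shows that $\sum_{\delta \leq 1} \lVert \pi_{t\#}\mu \ast \psi_{\delta} \rVert_p < \infty$ when $p>1$ is close to $1$. Thus $\pi_{t\#}\mu \in L^p$.

By Frostman's lemma in metric spaces \cite{howroyd}, for each $\alpha< \dim A$ some compact subset of $A$ supports a probability measure with $\mu(B(\omega,r)) \lesssim r^{\alpha}$. The statements about $A$ now follow from the above and from Lemma~\ref{generaldecay}. \end{proof}

\begin{proof}[Proof of Theorem~\ref{linethm}] The map $\Pi_t$ is the fixed point of a contraction on $C(\Sigma)$ which depends smoothly on $t$, so all the derivatives $\partial_t^i \Pi_t(\omega)$ are continuous on $J \times \Sigma$. By non-degeneracy and compactness, there is a $k$ such that
\[ \max_{i \leq k} \left\lvert \partial_t^i (\Pi_t(\omega) - \Pi_t(\omega')) \right\rvert \gtrsim 1 \quad \text{whenever } \omega_1 \neq \omega_1'. \]
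If $\omega$ and $\omega'$ have longest common prefix $w$, of length $n$, then
\[ \Pi_t(\omega) - \Pi_t(\omega') = D(t) \left( \Pi_t(\sigma^n \omega) - \Pi_t(\sigma^n \omega') \right). \]
Here $D$ is a product of $n$ difference quotients of the maps $\varphi_{i,t}$. Each factor is bounded away from zero and has bounded derivatives in $t$, so $\lvert \partial_t^i (1/D) \rvert \lesssim (n+1)^i / \lvert D \rvert$. By the Leibniz rule,
\begin{equation} \label{ifstype} \max_{i \leq k} \left\lvert \partial_t^i (\Pi_t(\omega) - \Pi_t(\omega')) \right\rvert \gtrsim (n+1)^{-k} \lvert D(t) \rvert. \end{equation}

Fix $t_0$ and $\epsilon>0$ with $h > \chi(t_0) + 2\epsilon$, and let $\varphi_{w,t}$ be the composition along $w$. By bounded distortion, $\lvert D(t) \rvert \gtrsim e^{-\epsilon n} \lVert \varphi_{w,t_0}' \rVert_{\infty}$ on an interval around $t_0$. On this interval, $\Pi$ has finite type for the metric
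\[ \dist(\omega,\omega') = e^{-2\epsilon n} \lVert \varphi_{w,t_0}' \rVert_{\infty}. \]
By the Shannon--McMillan--Breiman and Birkhoff theorems, $\mu$ has local dimension $h/(\chi(t_0)+2\epsilon)>1$ almost everywhere in this metric. Hence for some $\alpha>1$, it is a countable sum of measures which satisfy the hypothesis of Theorem~\ref{mainthm} with $m=1$. The result follows, since countably many such intervals cover $\{h>\chi\}$. \end{proof}

\section{Self-similar measures in higher dimensions} \label{sssection}

Assume the hypotheses of Theorem~\ref{ssthm}. Lemma~\ref{averaging} will be used with $m=1$. Condition (ii) of Definition~\ref{dispersed} will come from \eqref{hochman}, and condition (iii) from non-degeneracy and irreducibility.

Given $t$, let $\PP = \PP_t$ be the Bernoulli measure with weights $p_i(t)$, and let
\[ x(\omega) = \Pi_t(\omega), \qquad v(\omega) = \partial_t \Pi_t(\omega). \]
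For a random vector $y$, let $y_L$ be the dyadic cube of side $2^{-L}$ containing it. Shannon entropy and mutual information, in base $2$, are denoted by $\mathrm{H}$ and $\mathrm{I}$. For a word $w$, write $\varphi_{w,t}(y) = r_wO_wy+a_w$. Then
\begin{equation} \label{cocycle} x(w\omega) = r_wO_w x(\omega) + a_w, \qquad v(w\omega) = r_wO_w v(\omega) + (r_wO_w)' x(\omega) + a_w', \end{equation}
where primes denote derivatives in $t$, and $\lVert (r_wO_w)' \rVert \lesssim \lvert w \rvert r_w$. In particular, $(x,v)$ varies by $O((1+\lvert w \rvert) r_w)$ on the cylinder of $w$. The proof of \eqref{ifstype} applies with $D = r_wO_w$, and gives the same inequality with $r_w$ in place of $\lvert D \rvert$.

The first lemma says that the velocity is not a function of the position. If it were, the position would determine the whole trajectory, as for an ordinary differential equation.

\begin{lemma} \label{ode} For a.e.~$t$ with $s(t)>d$,
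\begin{equation} \label{positive} \limsup_{L \to \infty} L^{-1} \mathrm{H}(v_L \mid x_L) > 0. \end{equation} \end{lemma}

\begin{proof} Suppose not. By Egorov's theorem, $\mathrm{H}(v_L \mid x_L) = o(L)$ uniformly on a set $E \subseteq \{s>d\}$ of positive measure. Fix a density point $t \in E$ and a large integer $K$, let $\delta = 2^{-L}$, and let $\omega$ have law $\PP_t$. If $\lvert t'-t \rvert \leq \delta^{1/K}$, then the laws of the first $O(L)$ symbols under $\PP_t$ and $\PP_{t'}$ differ by $o(1)$ in total variation. So for such $t' \in E$, the entropy bound at $t'$ also holds with respect to $\PP_t$.

Call a scale $\tau$ good if $\Pi_{t'}(\omega)$ can be recovered up to $O(\delta)$, simultaneously for all $\lvert t'-t \rvert \leq \tau$, from $x_L$ and additional data of entropy $o(L)$. The scale $\delta$ is good. Suppose that $\tau \leq \delta^{1/K}$ is good, and choose $K+1$ points of $E \cap [t-\tau,t+\tau]$ with mutual distances $\gtrsim \tau$. The positions at these points are known up to $O(\delta)$. Further data of entropy $o(L)$ gives the velocities there up to $O(\delta)$. Since $\tau^{K+1} \leq \delta$, Lagrange interpolation then gives
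\begin{equation} \label{known} \partial_t^{i+1} \Pi_t(\omega) \quad \text{up to } O(\delta \tau^{-i}), \qquad 0 \leq i \leq K. \end{equation}
Let $\tau' = \min\{ \tau^{K/(K+1)}, \delta^{1/K} \}$. Then $\tau^{-i} (\tau')^{i+1} \leq 1$ for $0 \leq i \leq K$, so $\tau'$ is good by Taylor's theorem. After $O_K(1)$ steps, the scale $\delta^{1/K}$ is good.

By \eqref{known}, data of entropy at most $dL+o(L)$ therefore gives $\Pi_t(\omega)$ and its first $k$ derivatives up to $O(\delta^{1-k/K})$. By \eqref{ifstype}, this data determines the shortest prefix $w$ of $\omega$ with $r_w \leq \delta^{1-2k/K}$. By Wald's identity, that prefix has entropy $s(t)(1-2k/K)L + O(1)$. This contradicts $s(t)>d$ if $K$ is large. \end{proof}

The second lemma converts entropy bounds into power bounds, using local entropy averages in the manner of \cite{HS}. Its constants may depend on $t$.

\begin{lemma} \label{deviations} Fix $t$ such that $\dim \nu_t = d$ and \eqref{positive} holds.
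\begin{enumerate}
\item[(a)] For each $\eta>0$ there exists $c>0$ such that, for every $\delta \in (0,1)$, there is an event $\mathcal{G}$ with $\PP(\mathcal{G}^c) \lesssim \delta^c$ and $\PP(\mathcal{G} \cap \{ \lvert x - y \rvert \leq \delta\}) \lesssim \delta^{d-\eta}$ for all $y \in \R^d$.
\item[(b)] There exists $\gamma>0$ such that, for every dyadic $\rho<1$ and every assignment of affine hyperplanes $H_Q$ to the grid cubes $Q$ of side $\rho$,
\[ \sum_Q \PP\{ x \in Q, \ \dist(v,H_Q) \leq \rho \} \lesssim \rho^{\gamma}. \]
\end{enumerate} \end{lemma}

\begin{proof} For a unit vector $e$, let $G_L(e) = \mathrm{H}( \langle e,v \rangle_L \mid x_L)$. Conditioning on the first $q$ symbols and using \eqref{cocycle} gives
\[ G_L(e) \geq \sum_{\lvert w \rvert = q} p_w G_L(O_w^*e) - O_q(1), \]
where $p_w$ is the measure of the cylinder. By irreducibility, the vectors $O_w^*e$ with $\lvert w \rvert < d$ span $\R^d$. By compactness they do so uniformly in $e$, and hence $\sum_{\lvert w \rvert<d} G_L(O_w^*e) \geq \mathrm{H}(v_L \mid x_L) - O(1)$. Also $\mathrm{H}(x_L)/L \to d$, since $\dim \nu_t = d$. By \eqref{positive}, there is therefore a $c_0>0$ such that, for any $\kappa>0$, there are arbitrarily large $L$ with
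\begin{equation} \label{oneblock} \inf_e G_L(e) \geq 2c_0L, \qquad \mathrm{H}(x_L) \geq (d-\kappa)L, \qquad \log L \leq \kappa L. \end{equation}

Fix such an $L$, and let $\gamma = \kappa^2/L$. Let $N = nL$ with $n$ large, and let $\mathcal{A}$ be any event with $\PP(\mathcal{A}) \geq 2^{-\gamma N}$. For the rest of the proof, entropies are taken with respect to $\PP' = \PP(\, \cdot \mid \mathcal{A})$. Let $w_l$ be the shortest prefix of $\omega$ with $r_{w_l} \leq 2^{-lL}$, write $\omega = w_l \omega^l$, and let $X_l = x_{lL}$.

The first $O(L)$ symbols of $\omega^l$ determine $(x,v)(\omega^l)$ up to $O(2^{-L})$. As $l$ varies, these blocks of symbols have bounded overlap. The relative entropy of $\PP'$ with respect to $\PP$ is at most $\gamma N$. By the chain rule and Pinsker's inequality, the law of the $l$th block given $w_l$ is within $O((\gamma L)^{1/2}) = O(\kappa)$ of the Bernoulli law in total variation, on average over $w_l$ and $l<n$. A change of this size alters the entropy of a variable with $2^{O(L)}$ values by $O(\kappa L)$. Thus \eqref{oneblock} gives
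\begin{align} \label{blocksx} \sum_{l<n} \mathrm{H}(X_{l+1} \mid w_l) &\geq (d-O(\kappa))N, \\
\label{blocksv} \sum_{l<n/2} \mathrm{H}(Z_l \mid X_{l+1}, w_l) &\geq (c_0 - O(\kappa)) N, \end{align}
where $Z_l = \langle e, O_{w_l} v(\omega^l) \rangle_L$, for any fixed unit vector $e$.

Let $I_l = \mathrm{I}(w_{l+1} ; X_n \mid X_{l+1}, w_l) \geq 0$. Since $\mathrm{H}(X_l \mid w_l) = O(1)$,
\[ I_l = \mathrm{H}(X_n \mid w_l) - \mathrm{H}(X_n \mid w_{l+1}) - \mathrm{H}(X_{l+1} \mid w_l) + O(1). \]
Sum over $l<n$, and use \eqref{blocksx} and $\mathrm{H}(X_n) \leq dN + O(1)$. This gives
\begin{equation} \label{telescope} \mathrm{H}(X_n) \geq (d-O(\kappa))N, \qquad \sum_{l<n} I_l = O(\kappa N). \end{equation}

To prove (a), take $\kappa$ much smaller than $\eta$. Let $\mathcal{A}$ be the event that $\nu_t(X_n) \geq 2^{-(d-\eta)N}$. On this event $X_n$ takes at most $2^{(d-\eta)N}$ values, so \eqref{telescope} forces $\PP(\mathcal{A}) < 2^{-\gamma N}$. Now let $\mathcal{G} = \mathcal{A}^c$, with $2^{-N}$ comparable to $\delta$.

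To prove (b), take $\kappa$ much smaller than $c_0$, and let $n$ be minimal with $2^{-N} \leq \rho$. Let $e(X_n)$ be a unit normal to $H_Q$, where $Q \supseteq X_n$. Split the event in (b) into $O_L(1)$ events $\mathcal{A}$, on each of which $e(X_n)$ is within $2^{-L}$ of a fixed unit vector $e$. Suppose that one of them has $\PP(\mathcal{A}) \geq 2^{-\gamma N}$. Let $Y_l = \langle e(X_n), v \rangle_{lL}$. By the definition of $\mathcal{A}$,
\begin{equation} \label{smallentropy} \mathrm{H}(Y_n \mid X_n) = O(L). \end{equation}
Let $l<n/2$, and condition on $(X_n,w_l)$. Then the last two terms in the formula \eqref{cocycle} for $v(w_l\omega^l)$ are known up to $O(N2^{-N})$. Hence $Y_l$ takes $O(1)$ values, and $Y_{l+1}$ determines $Z_l$ up to $O(1)$ choices. Moreover $\mathrm{H}(Z_l \mid w_{l+1}) = O(\log L)$. It follows that
\begin{align*} \mathrm{H}(Y_{l+1} \mid Y_l, X_n) &\geq \mathrm{H}(Z_l \mid X_n, w_l) - O(1) \\
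&\geq \mathrm{H}(Z_l \mid X_{l+1}, w_l) - I_l - O(\log L). \end{align*}
Summing over $l<n/2$, and using \eqref{blocksv} and \eqref{telescope}, gives $\mathrm{H}(Y_n \mid X_n) \geq (c_0-O(\kappa))N$. For large $n$ this contradicts \eqref{smallentropy}. \end{proof}

\begin{proof}[Proof of Theorem~\ref{ssthm}] By \eqref{hochman} and Lemma~\ref{ode}, Lemma~\ref{deviations} applies at a.e.~$t$ with $s(t)>d$. These parameters form a countable union of sets $E$, on each of which (b) holds with a fixed $\gamma \leq 1$, and (a) holds with $\eta = \gamma/100$, with all constants uniform. Fix such an $E$.

Let $\delta$ be small, and let $\rho$ be the least dyadic number with $\rho^3 \geq \delta$. Given $t_0 \in E$, partition $\Sigma$ into the cylinders $B$ of the minimal words $w$ with $r_w(t_0) \leq \rho/\log(1/\rho)$. Let $p_B = \PP_{t_0}(B)$, and let $(y_B,b_B)$ be any value of $(x,v)$ on $B$. Let $\mathcal{G}_w$ be the event in (a) at scale $\delta/r_w$. Let $\mu_B$ be the restriction of $\PP_{t_0}$ to $\{w\omega : \omega \in \mathcal{G}_w\}$, regarded as a measure on the functions $t \mapsto \Pi_t(w\omega)$.

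Condition (i) of Definition~\ref{dispersed} follows from \eqref{cocycle}. Condition (ii) follows from (a), with $M = \delta^{-2\eta}$. Condition (iii) follows from $O(1)$ applications of (b), to neighbouring cubes and parallel hyperplanes. Thus $\mu = \sum_B \mu_B$ is $(\delta,\rho,\gamma,M)$-dispersed at $t_0$.

The discarded mass is at most a positive power of $\delta$. If $\lvert t-t_0 \rvert \leq \rho$, then by Hölder continuity the same is true of the total variation distance between $\PP_t$ and $\PP_{t_0}$ on the first $O(\log(1/\delta))$ symbols. These symbols determine $\Pi_t$ up to $\delta^2$. Hence $\lVert (\nu_t - j_{t\#}\mu) \ast \psi_{\delta} \rVert_1 \lesssim \delta^c$ for some $c>0$, and Lemma~\ref{averaging} gives
\[ \int_{\overline{E}} \lVert \nu_t \ast \psi_{\delta} \rVert_1 \, dt \lesssim \log(1/\delta) \left( \delta^c + \delta^{\gamma/24-\gamma/100} \right). \]
It follows that for a.e.~$t \in \overline{E}$, there is a $c'>0$ with
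\begin{equation} \label{pointwise} \lVert \nu_t \ast \psi_{\delta} \rVert_1 \lesssim \delta^{c'} \end{equation}
for all dyadic $\delta \leq 1$. Interpolation with the trivial $L^{\infty}$ bound shows that $\nu_t \in L^p$ for some $p>1$. \end{proof}

\section{Possible improvements and open problems} \label{discussion}

For $d=1$, the integrability in Theorem~\ref{ssthm} can be improved. Hochman's argument \cite{hochman1} shows that the system is exponentially separated for a.e.~$t$. At such a parameter, Shmerkin's theorem \cite[Theorem~6.6]{shmerkin19} gives $\lVert \nu_t \ast \psi_{\delta} \rVert_q \lesssim_{\epsilon} \delta^{-\epsilon}$ for every $q>1$ with
\begin{equation} \label{Lq} \sum_i p_i(t)^q r_i(t)^{1-q} < 1. \end{equation}
This condition is open in $q$, and it implies that $s(t)>1$. Interpolation with \eqref{pointwise} therefore shows that, for a.e.~$t$, the density of $\nu_t$ lies in $L^q$ for every $q>1$ satisfying \eqref{Lq}.

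The exponent $c$ in \eqref{decay} comes from a compactness argument, and no value is obtained for it. I have not determined the sharp size of the exceptional set in Theorem~\ref{mainthm}. In Theorem~\ref{ssthm} one would expect it to have dimension zero, as it does for Bernoulli convolutions \cite{shmerkin14}. The method gives no information about an individual parameter. Some non-degeneracy assumption is necessary, as a constant family of singular Bernoulli convolutions shows.

The degree $K$ in Lemma~\ref{generaldecay} tends to infinity as $\alpha$ approaches $m$. This is why $F$ is assumed to be $C^{\infty}$ in $t$, and Theorem~\ref{mainthm} does not contain the results of \cite{harris21,GGGHMW,PYZ} for curves of finite smoothness.

Finally, Theorem~\ref{mainthm} treats maps into $\R^m$ only when they are jets of a scalar function. It does not decide which curves of $m$-planes in $\R^n$ satisfy Marstrand's theorem when $1<m<n-1$; see \cite{CSWZ} for this problem. Even if the dimension statement is granted, Lemma~\ref{averaging} need not apply to such curves, because the velocities of overlapping pieces may all lie in a hyperplane. In Theorem~\ref{ssthm} this is ruled out by self-similarity and irreducibility.

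\end{document}
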